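\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\dG}{d\Gamma}
\newcommand{\EH}{E^{\rm HF}}
\newcommand{\VT}{V^{\rm TF}}
\newcommand{\br}{\bar r}
\newcommand{\bl}{\bar\ell}
\newcommand{\bk}{\bar k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
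\newcommand{\cX}{\mathcal X}

\begin{document}

\title{The correlation energy of large pseudo-relativistic atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the error of the Hartree--Fock approximation for neutral systems of total nuclear charge $Z$ with kinetic energy $\sqrt{c^2p^2+c^4}-c^2$. For atoms and linear molecules, in the Thomas--Fermi scaling, we prove that it equals $\frac{2(1-\ln2)}{3\pi^2}Z\ln Z+o(Z\ln Z)$. This holds uniformly from $c=\infty$ down to the critical value of $c$, which is included. For an arbitrary molecule the error has exact order $Z\ln Z$, and the same formula holds if the closed classical trajectories have measure zero.
\end{abstract}
\maketitle

\section{Introduction and results}

We model a neutral molecule with $Z$ electrons, in atomic units, by
\[
H=\sum_{i=1}^Z\Big\{T_i-\sum_{j=1}^M\frac{\lambda_jZ}{|x_i-Z^{-1/3}a_j|}\Big\}+\sum_{i<j}\frac1{|x_i-x_j|},
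\qquad T=\sqrt{-\alpha^{-2}\Delta+\alpha^{-4}}-\alpha^{-2},
\]
acting on $\bigwedge^ZL^2(\R^3;\mathbb C^2)$. The distinct points $a_j$ and the numbers $\lambda_j>0$, with $\sum\lambda_j=1$, are fixed. An atom is the case $M=1$, and $\alpha=0$ means $T=-\Delta/2$. We assume the condition for stability \cite{He},
\begin{equation}\label{crit}
0\le\alpha\lambda_jZ\le2/\pi,\qquad j=1,\dots,M.
\end{equation}
Let $E$ be the infimum of $\la\Psi,H\Psi\ra$ over normalised $\Psi\in C_0^\infty$, and $\EH$ the infimum over Slater determinants. The difference $\EH-E$ is the \emph{correlation energy}, the part of the binding energy which independent electrons cannot produce.

S{\o}rensen \cite{So} proved that Thomas--Fermi theory gives $E$ to order $Z^{7/3}$ for atoms, in the whole range \eqref{crit}. The term of order $Z^2$ was found in \cite{FSW,SSS}. The term of order $Z^{5/3}$ is due to Fefferman and Seco \cite{FS2} for non-relativistic atoms, and Ivrii \cite{Iv} treats subcritical $\alpha$. All these terms are already present in $\EH$. The best published bounds on the correlation energy that we know are $O(Z^{5/3-\delta})$ with a small $\delta>0$. They rest on the inequalities of Bach \cite{Ba} and Graf and Solovej \cite{GS}, and their relativistic version in \cite{Iv} excludes the critical coupling.

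The expected size is much smaller. The formula of Macke and of Gell-Mann and Brueckner \cite{GB} for the electron gas suggests
\[
\EH-E\sim AZ\ln Z,\qquad A=\frac{2(1-\ln2)}{3\pi^2}=0.0207\ldots
\]
For non-relativistic atoms this was derived formally by Kunz and Rueedi \cite{KR}. Burke, Cancio, Gould and Pittalis \cite{BCGP} tested it numerically and conjectured that it extends beyond atoms. For translation invariant gases there are rigorous results on a torus \cite{HPR,BNPSS,CHN}, and an upper bound in the thermodynamic limit \cite{BLPS}.

Let $\VT$ be the Thomas--Fermi potential of the neutral system with charges $\lambda_j$ at the points $a_j$. We shall refer to the usual non-periodicity condition of spectral asymptotics:
\begin{itemize}
\item[(NP)] The periodic points of the Hamiltonian flow of $p^2/2-\VT(x)$ have Liouville measure zero in the surface $\Sigma=\{p^2/2=\VT(x)\}$.
\end{itemize}

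\begin{thm}\label{main}
As $Z\to\infty$, uniformly in $\alpha$ satisfying \eqref{crit},
\[
(A-o(1))\,Z\ln Z\le\EH-E\le CZ\ln Z .
\]
If {\rm(NP)} holds, then $\EH-E=AZ\ln Z+o(Z\ln Z)$.
\end{thm}

\begin{thm}\label{np}
{\rm(NP)} holds if the points $a_j$ lie on a line. Hence $\EH-E\sim AZ\ln Z$ for atoms, for diatomic molecules and for all other linear molecules.
\end{thm}

So relativity does not affect the leading correlation energy, even at the critical coupling. For $M=1$, (NP) is a theorem of Fefferman and Seco \cite{FS1}. We do not prove (NP) for non-collinear nuclei.

\section{Organisation of the paper}

We expand $H$ around a Hartree--Fock minimiser. Section~\ref{mean} estimates its density and potential. For atoms, estimates of the potential are due to Solovej \cite{Sol} and, for subcritical $\alpha$, to Dall'Acqua and Solovej \cite{DS}. We use a compactness argument instead, which covers molecules and the critical coupling.

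No useful gap at the Fermi level is available. Section~\ref{fermi} bounds the states near that level by Morawetz multipliers, as in \cite{PV}, and by a virial identity at the nuclei.

In Section~\ref{loc} we localise the interaction with the formula of Fefferman and de la Llave \cite{FL} and attach an energy window to each piece. The transitions inside the windows are estimated by defect measures, in the spirit of \cite{Ga}. This is the only use of (NP).

Section~\ref{pairs} reduces the interaction to the term which creates two particle--hole pairs. Section~\ref{square} shows that second-order perturbation theory is correct for this term. Completing a square with cubic operators, and using their anticommutator, is an idea from \cite{Ha,CHN,GHNS}. Absorbing the cubic terms by positivity is also done in \cite{CHN}, and bounds on pair operators by the excitation energy go back to \cite{HPR}. The second-order energy is computed in Section~\ref{second}. Theorem~\ref{np} is proved in the Appendix.

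\section{The mean field}\label{mean}

Put $h=Z^{-1/3}$ and $c=\alpha^{-1}\gs Z$. Throughout, $Z$ is large, $\alpha=\alpha(Z)$ is arbitrary subject to \eqref{crit}, and constants are independent of both. For $\alpha=0$, terms with a factor $c^{-1}$ or $e^{-c|x|}$ are absent. For an operator $\Gamma$, $\|\Gamma\|_2$ is the Hilbert--Schmidt norm and $\rho_\Gamma$ the density.

We replace $|x-ha_j|$ by $\max(|x-ha_j|,\epsilon_0)$, where $0<\epsilon_0<1/Z$, and call the resulting nuclear potential $V_n$. No estimate will depend on $\epsilon_0$. As $\epsilon_0\downarrow0$ the forms decrease on $C_0^\infty$, so both infima converge. It therefore suffices to treat $V_n$.

There is a minimising determinant $\Omega$; the proofs in \cite{LS2,DSS} apply to the bounded potential $V_n$. Let $P$ project onto its orbitals, $Q=1-P$ and $\rho=\rho_P$. The orbitals are bounded, and they belong to the $Z$ lowest eigenvalues of $T-\varphi-X$, where
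\[
\varphi=V_n-\rho*|x|^{-1},\qquad X(x,y)=P(x,y)/|x-y| .
\]
Let $\mu\le0$ be the highest of these eigenvalues and put
\[
V=\varphi+\mu,\qquad F=T-V-X,\qquad\Pi_E=1(|F|\le E).
\]
Then $PF\le0\le QF$. Since $X\le\rho*|x|^{-1}$, also $F\ge T-V_n$.

Let $d(x)$ be the distance to the nearest nucleus and $r_*=h^{1/4}$. Put
\[
k(r)=\min\{(Z/r)^{1/2},r^{-2}\}\quad(1/Z\le r\le r_*),
\]
continued as a constant on either side, and $k(x)=k(d(x))$.

\subsection*{Kinetic and exchange energy}
By \cite[Appendix A]{So},
\[
\la u,Tu\ra=\tfrac12\iint n(x-y)|u(x)-u(y)|^2,\qquad 0\le n(z)\ls|z|^{-5}e^{-c|z|/2},\quad\int|z|^2n=3 .
\]
Hence, for real $G$ and $\Gamma\ge0$,
\begin{equation}\label{dc}
|\Tr\Gamma[G,[T,G]]|\ls\int|\nabla G|^2\,(n_1*\rho_\Gamma),
\end{equation}
where $n_1$ is a probability measure with density $\ls|z|^{-3}e^{-c|z|/4}$ off the origin. The symbol satisfies $T(T+2c^2)=c^2p^2$, $|\nabla^2T|\ls1$ and
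\[
\tfrac12|\nabla T|^2\le T_0:=p\cdot\nabla T-T=\frac{c^2T}{T+c^2}\le T .
\]
So if $\chi,\tilde\chi$ are cut-offs on the scale $\vr$, with $\tilde\chi=1$ on the support of $\nabla\chi$, then
\begin{equation}\label{com}
\begin{split}
\|[T,\chi]u\|&\ls\vr^{-1}\|T_0^{1/2}\tilde\chi u\|+\vr^{-2}\|u\|,\\
\la\tilde\chi u,T\tilde\chi u\ra&=\re\la\tilde\chi^2u,Tu\ra+O(\vr^{-2})\|u\|^2 .
\end{split}
\end{equation}
By \cite{SSS}, $|p|-2/(\pi|x|)\ge A_s|p|^{2s}-B_s$ with $A_s>0$ for $0<s<1/2$. We use this on the scale $1/Z$. Since $T$ increases with $c$ and $T\ge c|p|-c^2$, a partition of unity on the scale $h$ gives
\begin{equation}\label{hardy}
Z^2(1+|p|/Z)^{4/5}\ls T-V_n+CZ^2\le F+CZ^2 .
\end{equation}

Fix a radial $0\ne g\in C_0^\infty(B(0,1))$ with $0\le g\le1$. With $f=f_{z,\ell}=g((\cdot-z)/\ell)$ we have \cite{FL}
\[
|x-y|^{-1}=\int f(x)f(y)\,d\nu(f),\qquad d\nu=C_g\,\ell^{-5}dz\,d\ell .
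\]
Thus $X=\int fPf\,d\nu$. The part with $\ell\ge1/\kappa$ has norm $\ls\kappa$. The rest maps $u$ to a function whose square is at most $\rho(x)\int_{|x-y|<2/\kappa}|u(y)|^2|x-y|^{-2}dy$. Therefore
\begin{equation}\label{ex1}
\|1_BX\|\ls\kappa\qquad\text{if $\rho\ls\kappa^3$ on $B$.}
\end{equation}
From $|P(x,y)|^2\le\rho(x)\rho(y)$ and $\int|P(x,y)|^2dy=\rho(x)$ we also get
\begin{equation}\label{ex2}
\int\frac{|P(x,y)|^2}{|x-y|^i}\,dy\ls\kappa^i\rho(x),\quad i=1,2,\qquad\text{if $\rho\ls\kappa^3$ on $B(x,1/\kappa)$.}
\end{equation}

\subsection*{Density and potential}

\begin{lemma}\label{point}
Suppose $V\le\beta^2k^2$ where $d\ge1/Z$, with $\beta\ge1$. Let $E\ge0$ and $\kappa^2=\beta^2k^2+E$. Then the density of $1(F\le E)$ is $\ls\kappa^3+\kappa^6/c^3$ where $d\ge1/Z$.
\end{lemma}

\begin{proof}
Let $m(x)$ be the supremum of $|u(x)|$ over normalised $u\in\Ran1(F\le E)$. The density is at most $2m^2$. Put
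\[
\vr=\min(d/8,1/\kappa),\qquad w=\vr^{-3/2}+(c\vr^2)^{-3/2},\qquad m_*=\sup m/w .
\]
Since $V_n$ is bounded, $m_*<\infty$. Fix $x$. On $B(x,3\vr)$ the functions $\vr,w$ vary by bounded factors and $E+V\ls\vr^{-2}$; near the nuclei this follows from $V\ls Z/d$. Let $\bar\rho$ be the supremum of $\rho$ on this ball and $t=\epsilon(\vr^{-2}+\bar\rho^{1/3})^{-1}$, with $\epsilon$ small.

The functions $u_s=e^{sF}u$, $0\le s\le t$, have bounded norm and stay in the same subspace. Let $Y$ be the L\'evy process with generator $-T$ started at $x$. Let $\tau$ be the minimum of $t$ and its exit time from $B(x,\vr)$. The Feynman--Kac formula gives
\[
|u(x)|\ls\mathbb E|u_\tau(Y_\tau)|+\mathbb E\int_0^\tau|Xu_s(Y_s)|\,ds .
\]
Paths which do not exit contribute at most the $L^2$ norm of the heat kernel, which is $\ls t^{-3/4}+(ct)^{-3/2}$. The exit probability is $\ls t/\vr^2$ by Doob's inequality, so exits into $B(x,2\vr)$ contribute $\ls\epsilon m_*w$. Jumps beyond that ball contribute $\ls t\|n1_{|z|>\vr}\|_{L^2}\ls w$. By \eqref{ex2} the exchange term is $\ls\epsilon m_*w$. Hence
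\[
m(x)\le C\epsilon m_*w+C_\epsilon\big(w+\bar\rho^{1/4}+c^{-3/2}\bar\rho^{1/2}\big).
\]
Since $\bar\rho^{1/2}\ls m_*w$, $w\ge1$ and $c\to\infty$, this gives $m_*\ls1$.
\end{proof}

\begin{lemma}\label{blow}
Let $Z\to\infty$, $h\ls t\to0$ and $x_0=x_0(Z)$. Suppose that $t^4V$, $t^6\rho$ and $t/d$, evaluated at $x_0+t\,\cdot$, are locally uniformly bounded above on a connected open set. Suppose also that the maximum of $t^4V$ on some compact subset is bounded below. Then, along a subsequence, $t^4V\to\tilde V$ in $C^1_{\rm loc}$ and $t^6\rho\rightharpoonup\tilde\rho$, where
\begin{equation}\label{tf}
\Delta\tilde V=4\pi\tilde\rho,\qquad\tilde\rho=(2\tilde V)_+^{3/2}/(3\pi^2).
\end{equation}
If $y_Z\to y$, then $P$, rescaled to the length $t^2$ around $x_0+ty_Z$, converges to $1(p^2/2<\tilde V(y))$ locally in trace norm.
\end{lemma}

\begin{proof}
Since $\Delta V=4\pi\rho$, Harnack's inequality and interior estimates give compactness in $C^1_{\rm loc}$. On the length $t^2$, the operator $t^4F$ converges on $C_0^\infty$ to $p^2/2-\tilde V(y)$, by \eqref{ex1} and because $ct^2\to\infty$. The limit has no eigenvalues, so $P$ converges strongly. For a cut-off $\chi$ on this scale, $PF\le0$, \eqref{dc} and \eqref{ex2} give $\Tr(\chi P\chi T)\ls t^{-4}$. This yields convergence in trace norm, and hence the formula for $\tilde\rho$.
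\end{proof}

\begin{prop}\label{field}
{\rm(i)} $V\ls k^2$ and $\rho\ls k^3$ where $d\ge1/Z$.

{\rm(ii)} For $\Pi=1(F\le Z^2)$ we have $\int_{d\le32/Z}\rho_\Pi^{19/15}\ls Z^{4/5}$, and so $\int_{d\le32/Z}\rho_\Pi\ls1$.

{\rm(iii)} $h^4\mu\to0$, and $h^4V(h\,\cdot)\to\VT$ in $C^1_{\rm loc}(\R^3\setminus\{a_j\})$.

{\rm(iv)} $V\asymp k^2$ and $|\nabla V|\ls k^2/d$ where $2/Z\le d\ls h^{1/3}$. Moreover $\int_{d\ge h^{1/3}}\rho\ls h^{-1}$.
\end{prop}

\begin{proof}
(i) Suppose $\beta^2=\sup_{d\ge1/Z}V/k^2\to\infty$, and choose $x_0$ where the supremum is nearly attained. Since $V\ls Z/d$, we have $d(x_0)/h\to\infty$, and $t=(\beta k(x_0))^{-1/2}$ satisfies $h\ls t\ll d(x_0)$. Lemmas~\ref{point} and~\ref{blow} give a solution of \eqref{tf} on $\R^3$ which is bounded above and has $\tilde V(0)>0$. This contradicts the maximum principle (the Keller--Osserman argument). So $V\ls k^2$, and Lemma~\ref{point} bounds $\rho$.

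(ii) Let $\chi$ be a cut-off on the scale $1/Z$, equal to one where $d\le32/Z$. We have $\rho_\Pi\ls Z^3$ where $d\ge1/Z$, and $(\chi(x)-\chi(y))^2\ls Z|x-y|$. So \eqref{dc} gives
\[
\Tr(\chi\Pi\chi F)=\re\Tr(\chi^2F\Pi)+\tfrac12\Tr\Pi[\chi,[F,\chi]]\ls Z^2(1+\Tr\chi^2\Pi).
\]
Now use \eqref{hardy} and Daubechies' inequality \cite{Da}, $\Tr(|p|^{4/5}\Gamma)\gs\int\rho_\Gamma^{19/15}$ for $0\le\Gamma\le1$. For $I=Z^{-4/5}\int(\chi^2\rho_\Pi)^{19/15}$ we obtain $I\ls1+\Tr\chi^2\Pi\ls1+I^{15/19}$.

(iii) Put $b=-\mu$. If $V\le-b/2$ and $k\ll b$ on the support of $\chi$, then $\re\Tr(\chi^2FP)\le0$, \eqref{dc} and \eqref{ex2} imply
\begin{equation}\label{agmon}
b\int\chi^2\rho\ls\int|\nabla\chi|^2(n_1*\rho).
\end{equation}
If $bh^4\to\infty$, this leaves only $o(Z)$ electrons in $\{d\ge\epsilon h\}$, for each $\epsilon$. That contradicts (i) and (ii). So we may assume $bh^4\to b_\infty<\infty$. By Lemma~\ref{blow} with $t=h$, and by (i) and (ii), $\tilde\rho$ solves the Thomas--Fermi equation for the charges $\lambda_j$ with chemical potential $b_\infty$. This solution is unique, and has mass less than one if $b_\infty>0$ \cite{LS1}. But for $b_\infty>0$, \eqref{agmon} shows that no mass is lost at infinity. Hence $b_\infty=0$ and $\tilde V=\VT$.

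(iv) Recall that $\VT>0$ and $\VT\asymp|x|^{-4}$ at infinity \cite{LS1}. Choose $a$ so small that $a|x|^{-4}$ is a strict subsolution of \eqref{tf} and $\VT>2a|x|^{-4}$ for $|x|\ge C_0$. By Newton's theorem and neutrality, the mean of $\varphi$ over the sphere $|x|=t\ge C_0h$ is
\begin{equation}\label{newton}
\bar\varphi(t)=\int_{|y|>t}\rho(y)\big(t^{-1}-|y|^{-1}\big)dy\ge0 .
\end{equation}
We claim that, for some $a'>0$,
\begin{equation}\label{low}
V\ge a|x|^{-4}\qquad\text{for }C_0h\le|x|\le a'\min(r_*,b^{-1/4}).
\end{equation}
Otherwise the first radius $t$ at which equality occurs is $o(\min(r_*,b^{-1/4}))$ along a sequence, and $t/h\to\infty$ by (iii). Lemma~\ref{blow} gives a solution $\tilde V$ on $\R^3\setminus\{0\}$. By \eqref{newton} and Harnack's inequality, $|\tilde V|\ls|x|^{-4}$. We have $\tilde V\ge a|x|^{-4}$ for $|x|\le1$, and then for $|x|\ge1$ by comparison. Equality at a point of the unit sphere contradicts strictness.

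Next, $b\ls r_*^{-4}$. Otherwise $t=b^{-1/4}$ satisfies $h\ll t\ll r_*$ along a sequence. Since $\varphi$ is subharmonic for $|x|>t$, we have $\varphi\ls bt/|x|$ there. By \eqref{agmon} there are $o(t^{-3})$ electrons outside a radius $Ct$. So the limit $\tilde\varphi=\tilde V+1$ has mean zero on large spheres, and it tends to zero at infinity by Harnack's inequality. It is harmonic where $\tilde\varphi<1$, and positive near the origin by \eqref{low}. The minimum principle gives $\tilde\varphi\ge0$, and then $\tilde\varphi\equiv0$, a contradiction.

Now $V\asymp k^2$ follows from \eqref{low}, from (iii), and from $V=\lambda_jZ/d+O(h^{-4}+d^{-1})$ near the $j$th nucleus. Interior estimates give $|\nabla V|\ls k^2/d+dk^3\ls k^2/d$. Finally, \eqref{newton} at $t=r_*$ bounds the number of electrons outside $2r_*$ by $Cr_*^{-3}$, and (i) bounds the rest.
\end{proof}

\section{The states near the Fermi level}\label{fermi}

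\begin{lemma}\label{mor}
Let $d(x)\ls h^{1/3}$, $k=k(x)$, $1/k\le\vr\le d(x)/8$ and $E\ls k^2$. For $u\in\Ran\Pi_E$ put
\[
\cR=k^2\vr^{-1}\|u\|^2_{B(x,4\vr)}+\vr\,(E+k+\vr^{-2})^2\|u\|^2 .
\]
Then $|u|^2\ls\cR$ on $B(x,\vr/2)$, and $\|u\|^2_{B(x,\ell)}\ls\min(1,k\ell)^2\,\ell k^{-2}\cR$ for $\ell\le\vr/4$.
\end{lemma}

\begin{proof}
We first pass to a differential equation. Let $G_c=(T+2c^2)^{-1}$ and $U=2c^2G_cu$. Then
\[
-\tfrac12\Delta U=Tu=(V+F+X)u,\qquad u-U=G_cTu .
\]
The kernel of $G_c$ is positive with integral $(2c^2)^{-1}$. It decays exponentially on the scale $1/c$, as do its derivatives. If $\chi=1$ on $B(x,3\vr)$ is supported in $B(x,4\vr)$, then on $B(x,2\vr)$
\[
u-U=G_c(\chi Tu)+O\big(\vr^{-3/2}(c\vr)^{-2}\|u\|\big).
\]
Lemma~\ref{point} and \eqref{ex2} give $|\chi Tu|\ls k^{7/2}\|u\|$. Also $k\ls c$, $k^3\vr\ls c^2$ and $k^7\vr^3\ls c^4$. With \eqref{ex1} we find, on $B(x,2\vr)$,
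\[
|u-U|^2\ls\cR,\qquad k^4\|u-U\|^2+\|(-\tfrac12\Delta-V)U\|^2\ls\cR/\vr,\qquad\|U\|^2\ls\vr k^{-2}\cR .
\]
Cut $U$ off to a function $v$ supported in $B(x,3\vr/2)$, with $v=U$ on $B(x,\vr)$, and put $v_1=(-\frac12\Delta-V)v$. Caccioppoli's inequality gives $\|\nabla v\|^2\ls\vr\cR$ and $\|v_1\|^2\ls\cR/\vr$.

For $a(y)=(\ell^2+|y-x'|^2)^{1/2}$, integration by parts gives
\[
\re\la v_1,(2\nabla a\cdot\nabla+\Delta a)v\ra=\int\nabla^2a(\nabla\bar v,\nabla v)-\frac14\int\Delta^2a\,|v|^2+\int\nabla a\cdot\nabla V\,|v|^2 .
\]
The left side (by Hardy's inequality) and the last term are $O(\cR)$. Moreover $\nabla^2a\ge\ell^2a^{-3}$, and $-\Delta^2a=15\ell^4a^{-7}$ tends to $8\pi\delta_{x'}$ as $\ell\to0$. Hence $|v|^2\ls\cR$ and $\int_{B(x,2\ell)}|\nabla v|^2\ls\ell\cR$. This settles the case $k\ell\le1$. For $k\ell\ge1$ we test the equation with $U$ times a cut-off and use $V\gs k^2$:
\[
k^2\|U\|_{B(x,\ell)}^2\ls\int_{B(x,2\ell)}\big(|\nabla U|^2+\ell^{-2}|U|^2\big)+k^{-2}\cR/\vr\ls\ell\cR .\qedhere
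\]
\end{proof}

Close to a nucleus we need to know that such states cannot stay there.

\begin{lemma}\label{vir}
If $1/Z\le r\le h$ and $E\ls Zh/r$, then $\|1_{d\le r}\Pi_E\|^2\ls(r/h)^{1/6}$.
\end{lemma}

\begin{proof}
We may assume $r\ll h$ and put the nucleus at the origin. Let $\vr=h(r/h)^{2/3}$, so that $E+Z\ls k(\vr)/\vr$. For normalised $u\in\Ran\Pi_E$ let $v=\chi u$, where $\chi=1$ on $B(0,\vr)$ is supported in $B(0,2\vr)$. On this ball write $V=V_1+V_2-V_3$. Here $V_1$ is the potential of the nucleus and $V_3$ that of the electrons in $B(0,2/Z)$. By Proposition~\ref{field},
\[
V_1+x\cdot\nabla V_1\ge0,\qquad|V_2|+|x||\nabla V_2|\ls h^{-4}\le Z/\vr .
\]
We claim that $\|V_3v\|+\|\chi Xu\|\ls Z$. Outside $B(0,4/Z)$, and for the part of $X$ with $\ell\ge1/Z$, this follows as in \eqref{ex1}. For the rest, rescale by $1/Z$. Then $u$ is bounded in $L^{30/11}$ by \eqref{hardy}, and $\rho^{1/2}$ is bounded in $L^{38/15}_{\rm loc}$. The inequalities of H\"older and Young apply, since $\frac{15}{19}+\frac{11}{30}-\frac23<\frac12$. With \eqref{com} it follows that $v_1=(T-V_1-V_2)v$ has norm $\ls k(\vr)/\vr=(Z/\vr^3)^{1/2}$.

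Let $D=x\cdot\nabla+\frac32$ and $Y=\la v,T_0v\ra$. The virial identity reads
\[
2\re\la v_1,Dv\ra-\la v,v_1\ra=Y+\int|v|^2(1+x\cdot\nabla)(V_1+V_2).
\]
From $Txv=xTv-i(\nabla T)v$ we get $\|Txv\|\ls Z+Y^{1/2}$. Since $p^2=2T+T^2/c^2$, this gives $\|Dv\|^2\ls Z\vr+\vr Y^{1/2}+Y/Z^2$. Inserting this and using $Z\vr\ge1$, we find $Y\ls Z/\vr$.

As $T_0\gs\min(p^2,Z^2)$, Hardy's inequality bounds the mass of $v$ in $B(0,1/Z)$ by $C/(Z\vr)$. For $1/Z\le t\le r$ put $\psi=|x|^2/(|x|^2+t^2)$. Then $\|T\psi v\|\ls Z/t$ by \eqref{com}. Using $T^2/T_0=T+T^2/c^2$,
\[
\int\psi V_1|v|^2\le|\la\psi v,Tv\ra|+CZ/\vr\ls(Z/t)^{1/2}Y^{1/2}+Z/\vr .
\]
So the mass in $\{t\le|x|\le2t\}$ is $\ls(t/\vr)^{1/2}$. Summing over dyadic $t$ gives $(r/\vr)^{1/2}=(r/h)^{1/6}$.
\end{proof}

\section{Localisation of the interaction}\label{loc}

Let $\theta=(\ln Z)^{-1/4}$ and $\eps=1/\ln\ln Z$, and let $\ell_1$ be the largest dyadic number below $\theta h$. For dyadic $\ell\le r$, the \emph{cell} $\cC=\cC(r,\ell)$ consists of the $f_{z,\ell'}$ with $\ell/2<\ell'\le\ell$ and $r/2<\max(d(z),\ell')\le r$. In a cell we write $k=k(r)$. We have
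\[
\nu(\cC)\ls r^3\ell^{-4},\qquad\int_\cC1_{\operatorname{supp}f}\,d\nu\ls\ell^{-1}.
\]
A cell is \emph{long} if $\ell>\ell_1$. It is \emph{active} if $r>16/Z$ and $\eps^{-2}k^{-3/2}\le\ell\le\ell_1$, which forces $r\le h^{1/3}$. All other cells are \emph{short}. For an active cell put
\[
\br=\frac rh,\quad\bl=\frac\ell h,\quad\bk=h^2k=\min(\br^{-1/2},\br^{-2}),\quad\zeta=\bk\bl,\quad\eta=\eps\frac kr\,\br^{1/2}=\eps Z\bk\br^{-1/2}.
\]
The number $\eta\le\min(k^2,k/\ell)$ is the width of its \emph{window}. We have $(\ell\eta)^{-1}=\eps(\bk\br)^{1/2}\cdot\eps^{-2}k^{-3/2}/\ell$. Summing geometric series over the active cells gives
\begin{equation}\label{sums}
\sum\zeta^a\ls\theta^{a/2}\quad(a>0),\qquad\sum(\ell\eta)^{-1/2}\ls\eps^{1/2}.
\end{equation}
The numbers $\br,\bl,\bk$ lie between $\zeta^2$ and $\zeta^{-2}$. We write $A_1\preceq A_2$ if $A_1\le C\eps^{-C}|\ln\zeta|^CA_2$. By \eqref{sums}, quantities which are $\preceq\zeta^a$ have sum $o(1)$.

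On Hilbert--Schmidt operators $\xi=Q\xi P$ define $L\xi=F\xi-\xi F$, so that $L\ge0$. Put $S_f=\|QfP\|_2^2$.

\begin{lemma}\label{cell}
Let $f\in\cC(r,\ell)$ with $16/Z<r\ls h^{1/3}$ and $\ell\le\ell_1$, and let $B$ be its supporting ball. For $E\ls k^2$,
\begin{gather}
\Tr1_BP\ls k^3\ell^3,\qquad\Tr1_B\Pi_E\ls\ell^3(k^2/r+kE),\label{dos}\\
\|1_B\Pi_E\|^2\ls\min(1,k\ell)^2(\ell/r+\ell E/k),\label{ah}\\
\|L^{1/2}QfP\|_2^2\ls k^3\ell,\qquad S_f\ls(k\ell)^2\min(1,k\ell).\label{fsum}
\end{gather}
\end{lemma}

\begin{proof}
Use Lemma~\ref{mor} with $\vr\asymp\min(d,k/E)$, or Lemma~\ref{point} if this length is $\ls1/k$. This gives \eqref{ah}, which is trivial for $\ell\gs\vr$. It also bounds the density of $\Pi_E$ by $C(k^2/d+kE)$, evaluated at $x$, where $d\ge1/Z$. Integrating over $B$ gives \eqref{dos}. If $B$ meets $\{d\le4/Z\}$, then $\ell\asymp r$, and that region adds $O(1)$ by Proposition~\ref{field}(ii).

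For real $G$ we have the sum rule
\[
2\|L^{1/2}QGP\|_2^2=\Tr P[G,[T,G]]+\iint|P(x,y)|^2\frac{(G(x)-G(y))^2}{|x-y|}.
\]
If $G$ is supported in $\{d\ge4/Z\}$, then \eqref{dc} and \eqref{ex2} give
\begin{equation}\label{fsumG}
\|L^{1/2}QGP\|_2^2\ls\int k^3|\nabla G|^2+k^4|G|^2 .
\end{equation}
For $G=f$ this is $\ls k^3\ell$, since $k\ell^2\ls1$. The region $\{d\le4/Z\}$, if it is met, adds $O(\ell^{-2})$. Finally,
\begin{equation}\label{split}
\|QGP\|_2^2\le\Tr(|G|^2P\Pi_E)+E^{-1}\|L^{1/2}QGP\|_2^2,
\end{equation}
and $E=k/\ell$ gives $S_f\ls(k\ell)^2$. Also $S_f\le\Tr1_BP$.
\end{proof}

In an active cell let $N_\cC$ and $q_\cC$ be the bounds for $\Tr1_B\Pi_\eta$ and $\|1_B\Pi_\eta\|^2$ in \eqref{dos} and \eqref{ah}. Then
\begin{equation}\label{Nq}
\nu(\cC)N_\cC\ls\frac Z{\bl}\min(\br,\br^{-3/2}),\qquad\nu(\cC)N_\cC q_\cC\ls Z\min(1,\br^{-2})\min(1,k\ell)^2 .
\end{equation}

\begin{prop}\label{window}
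The sum $\cL=\sum_\cC\int_\cC\|\Pi_\eta f\Pi_\eta\|_2^2\,d\nu$ over the active cells is $O(Z\ln Z)$. If {\rm(NP)} holds, it is $o(Z\ln Z)$.
\end{prop}

\begin{proof}
A cell contributes at most $C\nu(\cC)N_\cC q_\cC$. For $\br\le1$, Lemma~\ref{vir} and Lemma~\ref{mor} with $\vr\asymp r$ improve $q_\cC$ by the factor $\br^{1/6}+(kr)^{-2}$. For fixed $r$ we have $\sum_\ell\min(1,k\ell)^2\ls\ln(2kr)$. This proves the first claim. It also shows that the cells with $\br\notin[1/a,a]$ contribute $\ls Z+a^{-1/6}Z\ln Z$.

Assume (NP) and fix $a$. We show that each of the $O(\ln Z)$ remaining cells contributes $o(Z)$, uniformly. Their windows lie in that of $\Pi=\Pi_{C\eps Z}$. Their supports lie in $h\cA$ for a compact set $\cA$ avoiding the $a_j$. Apply Lemma~\ref{mor} to $u=\Pi(\cdot,y)$, with centre $y$ and $\vr=\varsigma h$. For small fixed $\varsigma$,
\[
\int_\cC\|\Pi f\Pi\|_2^2\,d\nu\ls\frac Z\varsigma\,I(\varsigma)+o(Z),\qquad I(\varsigma)=h^2\int_{h\cA}\int_{|x-y|\le4\varsigma h}|\Pi(x,y)|^2dx\,dy .
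\]
It suffices to prove $\limsup_ZI(\varsigma)=o(\varsigma)$. For this we may pass to a subsequence, before letting $\varsigma\to0$.

Take $h$ as the unit of length. By \eqref{dos}, the kernels $h\Pi(x,y)$ are bounded in $L^2(\cA'\times\R^3)$ for compact $\cA'$ avoiding the nuclei. Apply $2c^2G_c$ in both variables. By the proof of Lemma~\ref{mor} this changes the kernels by $o(1)$ in $L^2_{\rm loc}$. The operator $-\frac12h^2\Delta-h^4V(h\,\cdot)$, in either variable, maps the result to $o(h)$. Hence a subsequence has a semiclassical defect measure $\cM$ on $\Sigma\times\Sigma$, no mass escapes to large momenta, and $\cM$ is invariant under the flow in each variable separately \cite[Chapter 5]{Zw}. Convergence of the potential in $C^1$ suffices here, since $\|[w,\operatorname{Op}_h(b)]\|\ls h\|\nabla w\|_\infty$ for $b\in C_0^\infty$.

The marginals of $\cM$ are dominated by the limit $m$ of $b\mapsto h^2\Tr(\operatorname{Op}_h(b)\Pi)$, up to the reflection $p\to-p$. We claim that $m$ is absolutely continuous on $\Sigma$. Let
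\[
b_N(x,p)=b(x,p)\,\chi\big(N(|p|-\sqrt{2\VT(x)})\big),\qquad\chi\in C_0^\infty,\quad\chi(0)=1,
\]
and write $\operatorname{Op}_h(b_N)u(x)=\la\psi_x,u\ra$. Then $m(|b|^2)=m(|b_N|^2)=\lim h^2\int\|\Pi\psi_x\|^2dx$. Put $w_x=1+|\cdot-x|/(Nh)$. Summing \eqref{ah} over dyadic balls gives $\|w_x^{-1}\Pi\|^2\ls Nh$. Also $\|w_x\psi_x\|^2\ls h^{-3}\int(|b_N|^2+N^{-2}|\nabla_pb_N|^2)\,dp$. Letting $N\to\infty$ we get $m(|b|^2)\ls\int_\Sigma|b|^2$ locally, as claimed.

Collision orbits have Liouville measure zero, since the flux through a sphere of radius $t$ around a nucleus is $O(t)$. So for $\cM$-almost every $(\xi,\xi')$ both orbits are complete and not periodic. Restrict $\xi$ to a compact set, which leaves finite mass. The sets $\{\xi'=\xi(t):j\le t<j+1\}$, $j\in\mathbb Z$, are then disjoint and have equal mass, so they are null. The same holds for the reversed orbit of $\xi$. Thus almost surely the two trajectories meet in $\R^3$ only transversally.

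In a product of small flow boxes, $\cM=dt\,dt'\otimes\cM'$. The area of $\{(t,t'):|x(t)-x'(t')|\le4\varsigma\}$ is always $O(\varsigma)$, and it is $o(\varsigma)$ if the trajectories meet at most transversally. Dominated convergence completes the proof.
\end{proof}

\section{Reduction to pair excitations}\label{pairs}

Let $\Psi$ be a normalised $Z$-particle state in the form domain, $\gamma$ its one-particle density matrix, and $\la\cdot\ra$ its expectation. Put $K=\dG(F)-\Tr FP\ge0$, $\sigma=Q-P$ and $\rho_f=\dG(f)-\Tr fP$. Normal ordering with respect to $\Omega$ gives
\[
H=\EH+K+W,\qquad W=\tfrac12\int W_f\,d\nu,
\]
where, with $U_f=(\Tr fP)f-fPf$,
\begin{align}
\la W_f\ra&=\Big\la\sum_{i\ne j}f(x_i)f(x_j)\Big\ra+\Tr U_fP-2\Tr U_f\gamma\label{W1}\\
&=\|\rho_f\Psi\|^2-S_f-\Tr f\sigma f(\gamma-P).\label{W2}
\end{align}
Since $\|a^*(u)\|=\|u\|$ for fermions, we have the two bounds
\begin{equation}\label{car}
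\|\dG(b_1b_2)\Psi\|^2\le\|b_1\|_2^2\Tr b_2\gamma b_2^*,\qquad\|\dG(b_1b_2)\Psi\|^2\le\|b_2\|_2^2\Tr b_1^*(1-\gamma)b_1,
\end{equation}
the second one if $\Tr b_1b_2=0$.

\subsection*{Short cells}
As $0\le U_f\le(\Tr fP)f$, \eqref{W1} gives $\la W_f\ra\ge-2\Tr fP\,\Tr f\gamma$. We claim that
\begin{equation}\label{short}
\int_{\rm short}\Tr fP\,\Tr f\gamma\,d\nu\ls\eps^{-4}Z+\la K\ra/Z .
\end{equation}
The cells with $r>16/Z$ give the first term, since $\sum_\ell k^3\ell^2\ls\eps^{-4}$ at each point. The others are supported in $\{d\le32/Z\}$. By the Hardy--Littlewood--Sobolev inequality they give at most $C\|\rho\|_{6/5}\|\rho_\gamma\|_{6/5}$, with norms on that set. With $\Pi=1(F\le Z^2)$ we have $\rho_\gamma\le2\rho_\Pi+2\rho_{\Pi^\perp\gamma\Pi^\perp}$. So Proposition~\ref{field}(ii), \eqref{hardy} and Daubechies' inequality bound the two norms by $CZ^{1/2}$ and $CZ^{1/2}(1+\la K\ra/Z^2)$.

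\subsection*{Long cells}
We have $2S_f=\iint|P(x,y)|^2(f(x)-f(y))^2$ and
\[
\int(f_{z,\ell}(x)-f_{z,\ell}(y))^2dz\asymp\ell^3\min(1,|x-y|^2/\ell^2).
\]
Hence, by \eqref{fsum} and Proposition~\ref{field}(iv),
\begin{equation}\label{long}
\int_{\rm long}S_f\,d\nu\ls\ell_1^{-4}\int S_{f_{z,\ell_1}}dz\ls h^{-1}\ell_1^{-2}\ls\theta^{-2}Z .
\end{equation}
From \eqref{W2},
\begin{align*}
\la W_f\ra+\Tr f^2(\gamma-P)&\ge S_f-2\|(1-\gamma)^{1/2}fP\|_2^2\\
&\ge-3S_f-4\|(1-\gamma)^{1/2}Pf\|_2^2 .
\end{align*}
The function $\int_{\rm long}f^2d\nu$ is a constant of order $\ell_1^{-1}$, and $\Tr\gamma=\Tr P$. By \eqref{dos} and Proposition~\ref{field}(iv), $\Tr P\Pi_E\ls h^{-2}$ for $E=h^{-2}$. So $\Tr P(1-\gamma)\ls h^{-2}+h^2\la K\ra$, and
\[
\int_{\rm long}\la W_f\ra\,d\nu\ge-C\theta^{-2}Z-o(1)\la K\ra .
\]

\subsection*{Active cells}
Let $P_-,P_0,P_+$ be the spectral projections of $F$ for $(-\infty,-\eta)$, $[-\eta,\eta]$, $(\eta,\infty)$, and $f_{ij}=P_ifP_j$. Put
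\[
\beta_f(s)=e^{-sL}f_{+-},\qquad B_f(s)=\dG(\beta_f(s))^*,\qquad B_f=B_f(0).
\]

\begin{lemma}\label{kin}
Let $a_f$ be $\beta_f(s)^*$, $f_{0+}$ or $f_{-0}$, where $P_0$ may be replaced by $PP_0$ or $QP_0$. Then
\[
\int_\cC\|\dG(a_f)\Psi\|^2d\nu\le\omega\la K\ra,\qquad\omega\preceq k\ell^2(1+\br^{-1/2})=\zeta\bl(1+\br^{-1/2})\ls\zeta .
\]
\end{lemma}

\begin{proof}
For $f_{0+}$ and $f_{-0}$ write $f=f^{1/2}f^{1/2}$ in \eqref{car}, with the Hilbert--Schmidt norm on the side of $P_0$. This gives the constant $CN_\cC/(\ell\eta)$.

Now split $\beta_f(s)^*$ according to energy. Consider first the part where the particle has energy above $k^2$, and then the remaining part where the hole does. In the same way each gives $Ck^3\ell^3/(\ell k^2)$. Split the rest into pieces where the larger of the two energies is of order $E=2^j\eta\le k^2$. By \eqref{car} and \eqref{dos} such a piece gives $Ck\ell^2(1+k/(rE))$. We may instead take the Hilbert--Schmidt norm of the whole piece. By \eqref{fsum} this gives $C\nu(\cC)k^3\ell/E^2\ls\bl^{-3}(Z/E)^2$. The second bound decays geometrically, and it is below $k\ell^2$ after $O(|\ln\eps\zeta|)$ steps. Now use the triangle inequality.
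\end{proof}

Let $\Lambda=(\ln Z)^{C_1}$ with $C_1$ large. An active cell is \emph{central} if $\Lambda^{-1}\le\br\le\Lambda$, $k\ell\ge\Lambda^{-1}$ and $\ell\le r/16$. Put
\[
\cV=\tfrac12\int_{\rm central}(B_f^*)^2\,d\nu .
\]

\begin{prop}\label{red}
On the $Z$-particle space,
\[
W\ge\cV+\cV^*-o(1)K-C\cL-o(Z\ln Z).
\]
\end{prop}

\begin{proof}
Only the active cells remain. Let $a=f_{-0}+f_{-+}+f_{0+}$ and $a_0=f_{--}+f_{00}+f_{++}$. Then $\rho_f=A_f+A_f^*+D$, with $A_f=\dG(a)$ and $D=\dG(a_0)-\Tr fP$. Hence
\[
\rho_f^2=|D+2A_f|^2-2A_f^*A_f+A_f^2+A_f^{*2}+\dG\big([a,a^*]+[a,a_0]+[a_0,a^*]\big).
\]
Multiplying out, with indices in $\{-1,0,1\}$, the sum of commutators is $f\sigma f+J$, where
\[
J=f_{--}^2-f_{++}^2-\sum_{i,j}f_{i0}\big(\operatorname{sgn}(i+j)+\sigma\big)f_{0j}.
\]
We have $\Tr f\sigma fP=S_f-\|PfP\|_2^2$ and $\Tr JP=\|PfP\|_2^2-\|Qf_{00}P\|_2^2$. So \eqref{W2} gives
\[
\la W_f\ra\ge2\re\la A_f^2\ra-2\|A_f\Psi\|^2-\|f_{00}\|_2^2+\Tr J(\gamma-P).
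\]
Put $\cN_f=\Tr f_{++}\gamma+\Tr f_{--}(1-\gamma)$, so that $\int_\cC\cN_f\,d\nu\ls\la K\ra/(\ell\eta)$. In the last trace, the blocks $++$ and $--$ of $J$ give $O(\cN_f)$, and the block $00$ gives at most $\|f_{00}\|_2^2$. The other blocks have middle index $0$, and give $O((N_\cC q_\cC\cN_f)^{1/2})$ by the Schwarz inequality. By \eqref{sums} and \eqref{Nq} the total is $\ls\cL+\eps^{1/2}(Z+\la K\ra)$. The terms $\|A_f\Psi\|^2$ add up to $o(1)\la K\ra$, by Lemma~\ref{kin}.

The operator $A'=A_f-B_f$ commutes with $B_f$, so $A_f^2-B_f^2=A'(A_f+B_f)$. Also $\|A'^*\Psi\|^2\le\|A'\Psi\|^2+CN_\cC$. Therefore
\[
\int_\cC|\la A_f^2-B_f^2\ra|\,d\nu\ls\omega\la K\ra+\big(\nu(\cC)N_\cC\,\omega\la K\ra\big)^{1/2}.
\]
By \eqref{Nq}, $\nu(\cC)N_\cC\,\omega\preceq Z\zeta$, so these terms add up to $o(Z+\la K\ra)$.

In the same way, $\int_\cC|\la B_f^2\ra|\,d\nu$ is bounded with $S_f$ in place of $N_\cC$. By \eqref{fsum},
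\[
\omega\int_\cC S_f\,d\nu\preceq Z\min(\br,\br^{-3})\min(1,k\ell).
\]
For a cell which is not central, this is either $\preceq Z/\Lambda$, or else $\br\ls\bl$ and it is $\preceq Z\zeta$. There are $O(\ln^2Z)$ active cells. So these terms also add up to $o(Z+\la K\ra)$.
\end{proof}

\section{Lower and upper bounds}\label{square}

By the particle--hole transformation we regard $\Omega$ as the vacuum of the Fock space over $\mathfrak h=\Ran Q\oplus\overline{\Ran P}$. Then $K=\dG(e)$ with $e=|F|$. For $\tau\in\bigwedge^n\mathfrak h$ let $b^*(\tau)$ be exterior multiplication by $\tau$. Define
\[
\Theta=K^{-1}\cV\Omega=\frac12\int_0^\infty\!\!\int_{\rm central}\beta_f(s)\wedge\beta_f(s)\,d\nu\,ds,\qquad E_2=\la\Theta,K\Theta\ra .
\]

\begin{prop}\label{E2}
$\|\Theta\|\to0$ and $E_2=AZ\ln Z+o(Z\ln Z)$.
\end{prop}

This is proved in the next section. Here we deduce Theorem~\ref{main} from it.

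For a central cell define $\Phi_s\phi=\int_\cC\phi(f)\beta_f(s)\,d\nu$ on $L^2(\cC,\nu)$, and put $E_s=\min(k/\ell,\,1/s+k/r)$. We claim that
\begin{equation}\label{gram}
\|\Phi_s\|^2\ls k\ell^2E_s,\qquad\|\Phi_s\|_2^2\ls r^3E_s^2,\qquad\|L^{1/2}\Phi_s\|^2\ls k^3 .
\end{equation}
Indeed, $G=\int_\cC\phi(f)f\,d\nu$ satisfies $|G|^2+\ell^2|\nabla G|^2\ls\ell^{-1}\int_\cC|\phi|^21_{\operatorname{supp}f}\,d\nu$. So \eqref{fsumG} gives the third bound. The first follows from \eqref{split}, and from $\|\Phi_s\phi\|^2\le\Tr|G|^2Pe^{-2s|F|}$ and \e<br>qref{dos}. The second follows from \eqref{fsum} and from
\[
\|\beta_f(s)\|_2^2\le\|1_Be^{-s|F|}\|^2\,\Tr1_BPe^{-2s|F|}.
\]
Here we use $\|1_B\Pi_E\|^2\ls\ell/r+\ell E/k$ for all $E$. For $k^2\le E\le k/\ell$ this follows from Lemma~\ref{point}.

\subsection*{The lower bound}
Let $(\phi_j)$ be an orthonormal basis of $\mathfrak h$ in the form domain of $e$, and put $b_j=b(\phi_j)$ and $\tilde b_j=b(e^{1/2}\phi_j)$. Then
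\[
\cV=\sum_j\tilde b_j^*\,b^*(\tilde b_j\Theta),\qquad\sum_j\|\tilde b_j\Theta\|^2=E_2 .
\]
For $\tau\in\bigwedge^3\mathfrak h$, Wick's theorem gives
\[
\{b(\tau),b^*(\tau)\}=\|\tau\|^2-\tfrac12\sum_{i,j}|b(b_ib_j\tau)|^2+\sum_i|b(b_i\tau)|^2 .
\]
So the Schwarz inequality yields
\begin{equation}\label{cs}
|\la\cV\ra|^2\le\la K\ra\big(E_2+\cX(\Theta)^2\big),\qquad\cX(\Theta)^2=\sum_{i,j}\|b(b_i\tilde b_j\Theta)\Psi\|^2 .
\end{equation}
We show that $\cX(\Theta)^2=o(1)\la K\ra$. Since $\cX$ is a seminorm, we may treat each cell and each $s$ separately. From
\[
\tfrac12b_i\tilde b_j(\beta\wedge\beta)=(b_i\tilde b_j\beta)\,\beta-(\tilde b_j\beta)\wedge(b_i\beta)
\]
we get a direct term $\cX_1(s)$ and an exchange term $\cX_2(s)$.

The direct term is the norm of $\int_\cC\overline{L^{1/2}\beta_f(s)}\otimes B_f(s)\Psi\,d\nu$. By Lemma~\ref{kin} it is at most $\|L^{1/2}\Phi_s\|(\omega\la K\ra)^{1/2}$. As $L\ge2\eta$ on these vectors, \eqref{gram} gives
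\[
\|L^{1/2}\Phi_s\|^2\ls\min\big\{k^3,\;s^{-1}k\ell^2(1/s+k/r)e^{-s\eta}\big\}.
\]
Hence $\int\cX_1\,ds\preceq(\zeta\la K\ra)^{1/2}$, and the sum over the cells is $o(1)\la K\ra^{1/2}$.

For the exchange term we ignore powers of $\ln Z$. Up to these, $k=h^{-2}$, $r=h$, $\eta=Z$ and $h^2\le\ell\le h$. We have $B_f(s)^*=\int f(x)\,b^*(u_x^+)b^*(u_x^-)\,dx$, summed over spin, where $u_x^\pm$ is $e^{-s|F|}P_\pm\delta_x$ regarded as an element of $\mathfrak h$. The maps $G\mapsto\int G(x)u_x^\pm dx$ have norm at most $1$, and at most $s^{-1/2}$ when followed by $e^{1/2}$. With $w(x,y)=\int_\cC f(x)f(y)\,d\nu\ls\ell^{-1}$ it follows that
\[
\cX_2(s)^2\ls s^{-1}\sum_{\pm,\pm'}\iint w(x,y)^2\|b(u_x^\pm)b(u_y^{\pm'})\Psi\|^2dx\,dy .
\]
Now $\int\|b(u_y^\pm)\Psi\|^2dy\le e^{-2s\eta}\la K\ra/\eta$. For $s\ge Z^{-2}$, Lemma~\ref{point} gives $\|u_x^\pm\|^2\ls k^3+s^{-3/2}$. Thus
\[
\cX_2(s)^2\ls s^{-1}\ell\,(k^3+s^{-3/2})e^{-2s\eta}\la K\ra/\eta,\qquad s\ge Z^{-2}.
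\]
For $s\le Z^{-2}$ we use the triangle inequality in $f$ and $\sum_i\|b(b_i\beta_f(s))\Psi\|^2\le\la K\ra/\eta$. With \eqref{fsum} this gives $\cX_2(s)\ls\nu(\cC)(k^3\ell\la K\ra/\eta)^{1/2}$. Altogether $\int\cX_2\,ds\ls(h\la K\ra)^{1/2}$, up to a power of $\ln Z$.

So $\cX(\Theta)^2=o(1)\la K\ra$. By \eqref{cs} and Proposition~\ref{red},
\[
\la H\ra-\EH\ge(1-o(1))\la K\ra-2(E_2\la K\ra)^{1/2}-C\cL-o(Z\ln Z).
\]
Minimising over $\la K\ra$ gives
\begin{equation}\label{lower}
\EH-E\le(1+o(1))E_2+C\cL+o(Z\ln Z).
\end{equation}

\subsection*{The upper bound}
We use the trial state $\Omega-\Theta$. First we show that
\begin{equation}\label{third}
\la\Theta,W\Theta\ra\le o(Z\ln Z).
\end{equation}
The vector $\Theta$ has exactly two particles and two holes. So $\la\Theta,W\Theta\ra$ equals $\int\|\dG(PfQ)\Theta\|^2d\nu$ plus the Coulomb energy of these four charges.

We bound the integral by \eqref{car}. For short cells we use \eqref{short}, and for long cells \eqref{long}. For active cells we use Lemma~\ref{kin}, and the bound $2\|f_{00}\|_2^2\|\Theta\|^2$ for the block $Pf_{00}Q$. The result is $o(1)E_2+CZ\ln Z\,\|\Theta\|^2$.

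In the Coulomb energy we drop the attractive terms. Kato's inequality in either variable and interpolation give $|x_1-x_2|^{-1}\ls|p_1|^{1/2}|p_2|^{1/2}$. By \eqref{hardy} this is $\ls Z^{-3}(e_1+Z^2)(e_2+Z^2)$. So the repulsion is $\ls Z\|\Theta\|^2+Z^{-3}\|\cV\Omega\|^2$. By \eqref{fsum}, $\|\cV\Omega\|\ls\int_{\rm central}S_f\,d\nu\ls Z^{5/3}\Lambda^C$. This proves \eqref{third}.

By Propositions~\ref{window} and~\ref{red}, the form $\mathcal P=W-\cV-\cV^*+o(1)K+CZ\ln Z$ is non-negative. We have $\la\Omega,\mathcal P\Omega\ra\ls Z\ln Z$. By \eqref{third} and $\|\Theta\|\to0$, $\la\Theta,\mathcal P\Theta\ra=o(Z\ln Z)$. The Schwarz inequality now gives
\[
\la\Theta,W\Omega\ra-E_2=\la\Theta,\mathcal P\Omega\ra=o(Z\ln Z).
\]
So the expectation of $H-\EH$ in $\Omega-\Theta$ is at most $-E_2+o(Z\ln Z)$, while the norm of this vector tends to one. Together with \eqref{lower} and Propositions~\ref{window} and~\ref{E2}, this proves Theorem~\ref{main}.\qed

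\section{The second-order energy and Thomas--Fermi theory}\label{second}

We prove Proposition~\ref{E2}. For a set $\cG$ of functions $f$ in central cells, let $\cV_\cG$ be the corresponding part of $\cV$. With $\la\beta,\beta'\ra=\Tr\beta^*\beta'$ and $\beta_f=\beta_f(s)$,
\begin{gather}
E_2=2\int_0^\infty\|e^{-sK}\cV\Omega\|^2ds,\notag\\
\|e^{-sK}\cV_\cG\Omega\|^2=\frac12\iint_{\cG\times\cG}\big(\la\beta_f,\beta_g\ra^2-\Tr\beta_f^*\beta_g\beta_f^*\beta_g\big)\,d\nu\,d\nu .\label{mp}
\end{gather}

\subsection*{The relevant scales}
If $\cG$ lies in one cell, \eqref{mp} is $\ls\|\Phi_s\|^2\|\Phi_s\|_2^2$. By \eqref{gram}, and since $K\ge4\eta$ on $\cV_\cG\Omega$,
\begin{equation}\label{dom}
s\|e^{-sK}\cV_\cG\Omega\|^2\ls Z\min(\br^{3/2},\br^{-3})\min\Big\{\frac{sk}\ell,\Big(\frac\ell{sk}\Big)^2\Big\}+sk^4\ell^2e^{-s\eta}.
\end{equation}
Integrating, we find that the cell contributes $\ls(r^3k^2\ell)^{1/2}+k^2\ell/\eta\preceq\zeta^{1/4}$ to $\|\Theta\|$. So $\|\Theta\|\to0$.

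Fix a large $a$ and a small $\delta>0$. For $s\in I=[h^{4-\delta},h^{3+\delta}]$ put
\[
l=s/h^2,\qquad\cG_s=\{f_{z,\ell}:\ h/a\le d(z)\le ah,\ \ a^{-5}l\le\ell\le a^5l\},
\]
and let $\cG_s$ be empty for other $s$. We estimate $s^{1/2}e^{-sK}(\cV-\cV_{\cG_s})\Omega$ in $L^2(ds/s)$ by the triangle inequality and \eqref{dom}.

The last term of \eqref{dom} has integral $\ls Z\zeta^2/\eps$, and contributes $o(Z^{1/2})$. Consider the square root of the first term, for fixed $r$. Its sum over $\ell$ is $\ls Z^{1/2}\min(\br^{3/4},\br^{-3/2})$ for every $s$. It decays like a power of $s$ outside $[k^{-2}/\Lambda,\,h/k]$. If $1/a\le\br\le a$ and $s\in I$, the values of $\ell$ omitted from $\cG_s$ gain a factor $a^{-3/2}$. Hence the norm in question is
\begin{equation}\label{tail}
\ls(a^{-3/4}+\delta^{1/2}+o(1))\,(Z\ln Z)^{1/2}.
\end{equation}

From now on $s\in I$, and constants may depend on $a$ and $\delta$. Put $\hbar=h^2/l\le h^\delta$. The exchange part of \eqref{mp} is at most $\Tr Y^2$, where $Y=\int_{\cG_s}\beta_f\beta_f^*\,d\nu$. Since $\|Y\|\ls l^{-1}$ and $\Tr Y\ls h^3l^{-4}\hbar^{-2}$, we get $s\Tr Y^2\ls Z\hbar^2=o(Z)$. In the direct part we may replace $\beta_f$ by $e^{-sL}QfP$. Indeed, the difference has squared norm $\ls N_\cC=o(\hbar^{-2})$, and the bounds \eqref{gram} hold for both families.

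\subsection*{The local limit}
Around a point $z$ with $h/a\le d(z)\le ah$ we use the variable $y=(x-z)/l$. Put $p=-i\hbar\nabla_y$, $\cH=sF$ and $p_F=(2\VT(z/h))^{1/2}$.

\begin{lemma}\label{local}
Let $f,g\in C_0^\infty$ be real functions of $y$, and $\hat f(q)=\int fe^{-iqy}dy$. Uniformly in $s$ and $z$,
\[
\hbar^2\la QfP,e^{-2sL}QgP\ra=\int\overline{\hat f}\,\hat g\,\Gamma\,\frac{dq}{(2\pi)^3}+o(1),\qquad\Gamma(q)=\frac{p_F^2|q|}{2\pi^2}\int_0^1ue^{-2p_F|q|u}du .
\]
\end{lemma}

\begin{proof}
We may assume that $z/h$ converges. The measure
\[
m(d\omega)=\hbar^2\la QfP,1(sL\in d\omega)QgP\ra
\]
has bounded variation by \eqref{fsum}, and $|m|([0,\omega])\ls\omega+o(1)$ by \eqref{dos}. The Fourier transform of $m(d\omega)-\overline{m}(-d\omega)$ is
\[
C(t)=\hbar^2\Tr\big([P,f]\,e^{it\cH}ge^{-it\cH}\big).
\]
So it suffices to find the limit of $C(t)$ for each $t$.

Put $\|Y\|_*=\|YP(1+|\cH|)^{-1/2}\|_2$. By \eqref{fsum}, for all $\tau$,
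\begin{equation}\label{dual}
|\Tr[P,f]e^{i\tau\cH}Ye^{-i\tau\cH}|\ls\hbar^{-1}(\|Y\|_*+\|Y^*\|_*).
\end{equation}
Call $Y$ \emph{negligible} if $\|Y\|_*+\|Y^*\|_*=o(\hbar^{-1})$. By \eqref{dos}, $\|\la y\ra^{-n}\|_*^2\ls\hbar^{-2}\ln Z$ for large $n$. The electrons with $|y|\gs h/l$ are harmless here, because $h/l\ge h^{-\delta}$. So $Y$ is negligible if $Y\la y\ra^n$ and $Y^*\la y\ra^n$ have norm $O(h^\delta)$.

In these units $\hbar\cH=\tilde T-h^4V-h^4X$, where $\tilde T=h^4T=p^2/2+O(h^2p^4)$. On bounded sets $|\nabla_yh^4V|\ls h^\delta$. For $\chi\in C_0^\infty$, \eqref{ex1} and \eqref{ex2} give
\begin{equation}\label{xs}
s\|\chi X\|_2+s\|X\chi\|\,\|\chi P\|_2\ls l\hbar^{-3/2}=o(\hbar^{-1}).
\end{equation}
Let $b\in C_0^\infty$ equal one for $|p|\le2p_F$. For $|\tau|\le|t|$ let $G_\tau=\chi\operatorname{Op}_\hbar(g(y+\tau p)b(p))\chi$, where $\chi=1$ near the spatial supports of these symbols. Then $\partial_\tau G_\tau-i[\cH,G_\tau]$ is negligible. For the kinetic term this is the symbolic calculus. For the potential it is the bound on $\nabla V$, and for $X$ it is \eqref{xs}.

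Also $g-G_0$ is negligible. To see this, let $u$ be an orbital, with $\cH u=-\omega u$ and $\omega\ge0$, and let $V_0=h^4V(z)$. Then
\[
(\tilde T+\hbar\omega-V_0)gu=(h^4V-V_0)gu+[\tilde T,g]u+h^4gXu .
\]
On the support of $1-b$ the symbol on the left is $\gs1+\tilde T$. Hence
\[
\|(1-b(p))gu\|\ls h^\delta\|\la y\ra^{-n}u\|+h^4\|gXu\|,
\]
and we apply \eqref{xs}. The order of $b(p)$ and $g$ is immaterial, up to a negligible operator.

Duhamel's formula and \eqref{dual} now give $C(t)=\hbar^2\Tr P[f,G_t]+o(1)$. The commutator has leading symbol $i\hbar\nabla f\cdot\nabla_p(g(y+tp)b(p))$. By Lemma~\ref{blow} and dominated convergence, and then Gauss' theorem,
\begin{align*}
C(t)&\to\frac{2i}{(2\pi)^3}\int\!\!\int_{|p|<p_F}\nabla f\cdot\nabla_p\,g(y+tp)\,dp\,dy\\
&=\frac{2p_F^2}{(2\pi)^6}\int\overline{\hat f}\,\hat g\int_{S^2}(q\cdot n)\,e^{itp_Fq\cdot n}\,dn\,dq .
\end{align*}
The limit of $m$ is the part with $q\cdot n>0$. Integrating $e^{-2\omega}$ gives the lemma.
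\end{proof}

We also need that distant pairs do not contribute. For $f\in\cG_s$, integrating over the $g\in\cG_s$ whose centres are farther than $Nl$ from that of $f$, we claim
\begin{equation}\label{tight}
\lim_{N\to\infty}\limsup_{Z\to\infty}\,\sup_{s,f}\ l\hbar^4\int|\la QfP,e^{-2sL}QgP\ra|^2d\nu(g)=0 .
\end{equation}
By duality, let $G=\int\phi(g)g\,d\nu$ with $\|\phi\|=1$. Put $u=Qe^{-2|\cH|}$ and $v=Pe^{-|\cH|}$. We must bound $\Tr(vfuGv)$, where $\|vf\|_2\ls\hbar^{-1}$ and $\|Gv\|_2\ls l^{-1/2}\hbar^{-1}$.

Replace $u$ by a function $\tilde u(\cH)$, with $\tilde u$ continuous and vanishing at infinity, which agrees with $u$ where $|\cH|>\omega$. By \eqref{dos} the error is $\ls(\omega+o(1))^{1/2}l^{-1/2}\hbar^{-2}$. Let $\chi$ be a cut-off on the scale $N$ in $y$ which separates $f$ from $G$, so that $f\tilde uG=f[\chi,\tilde u]G$. By \eqref{com} and \eqref{ex1}, $\|[\chi,\cH](\cH\pm i)^{-1}\|\ls N^{-1}+o(1)$. By the Stone--Weierstrass theorem, $\|[\chi,\tilde u(\cH)]\|\to0$ in the iterated limit. Letting $\omega\to0$ proves \eqref{tight}.

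\subsection*{The constant}
The multiplier of $\int_{a^{-5}\le\ell\le a^5}f(x)f(y)\,d\nu$ is a function $w_a(q)\ge0$ which increases to $4\pi/q^2$ as $a\to\infty$. We insert Lemma~\ref{local} and \eqref{tight} in \eqref{mp}, and use $sl^{-5}\hbar^{-4}=h^{-6}$. With $x=z/h$ we get, uniformly for $s\in I$,
\[
\frac sZ\|e^{-sK}\cV_{\cG_s}\Omega\|^2\to\int_{1/a\le\min_j|x-a_j|\le a}\ \frac12\int w_a^2\,\Gamma^2\frac{dq}{(2\pi)^3}\,dx .
\]
As $a\to\infty$ the integrand in $x$ increases to
\[
\frac12\int\Big(\frac{4\pi\Gamma}{q^2}\Big)^2\frac{dq}{(2\pi)^3}=\frac{p_F^3}{2\pi^4}\int_0^1\!\!\int_0^1\frac{uu'}{u+u'}\,du\,du'=\frac{1-\ln2}{\pi^2}\cdot\frac{p_F^3}{3\pi^2}.
\]
The last factor is the Thomas--Fermi density, which has integral one. Moreover $\int_Ids/s=\frac13(1-2\delta)\ln Z$. By \eqref{tail} we may let $Z\to\infty$, and then $a\to\infty$ and $\delta\to0$. This gives
\[
\frac{E_2}{Z\ln Z}\to2\cdot\frac13\cdot\frac{1-\ln2}{\pi^2}=A,
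\]
and ends the proof of Proposition~\ref{E2}.\qed

\appendix
\section{Closed trajectories in linear molecules}

We prove Theorem~\ref{np}. For $M=1$, Fefferman and Seco \cite{FS1} show that the action $\int(2\VT-\lambda^2/r^2)_+^{1/2}dr$ has strictly negative second derivative in the angular momentum $\lambda$. So the apsidal angle is strictly monotone, and only countably many values of $\lambda$ give closed orbits.

Let $M\ge2$. The potential $\VT$ is positive and real analytic off the nuclei \cite{LS1}. The trajectories in $\Sigma$ are the geodesics of $2\VT dx^2$. The angular momentum $\lambda$ about the molecular axis is conserved. We have $\lambda^2\le2|x-a_j|^2\VT(x)$ for each $j$, so geodesics with $\lambda\ne0$ stay in compact sets away from the nuclei. Thus the geodesic flow is complete and analytic on the connected set $\Sigma_+=\{\lambda>0\}$.

Suppose that (NP) fails. By reflection, the periodic points have positive measure in $\Sigma_+$. Then some local return map has a fixed point set of positive measure, and so it is the identity by analyticity. Closed geodesics in a connected family have a common length $\ell_*$. So the flow over the length $\ell_*$ is the identity on an open set, and hence on $\Sigma_+$. By continuity it is the identity on every geodesic in a fixed plane through the axis which exists for that length.

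Near a nucleus, \eqref{tf} and Schauder estimates give, with $r=|x-a_j|$,
\[
\VT=\lambda_j/r+(\text{affine function})+c_jr^{1/2}+O(r^{3/2}),\qquad c_j>0,
\]
and each derivative of the remainder loses one power of $r$. In the plane we use the Levi-Civita coordinate $x-a_j=u^2$, $u\in\mathbb C$. The geodesics become the zero-energy solutions of $\ddot u=\nabla\mathcal U$, where
\[
\mathcal U=4|u|^2\VT=\mathcal U_0+4c_j|u|^3,\qquad\mathcal U_0\in C^4,\quad\mathcal U_0(0)>0 .
\]
They continue through $u=0$. The segment between two adjacent nuclei thus becomes a closed geodesic. Nearby geodesics without collisions are dense, so the return map over the length $\ell_*$ is the identity near it.

Consider curves of data in the energy surface, starting on this geodesic, of the form
\begin{equation}\label{curve}
\xi(s)=\xi_0+s\xi_1+s^2\xi_2+s^3\ln(1/s)\,\xi_3+O(s^3),\qquad s\downarrow0 .
\end{equation}
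Smooth canonical maps preserve this form and the symplectic product $[\xi_1,\xi_3]$, where $[(u,v),(u',v')]=u\cdot v'-v\cdot u'$. So does passing to a transversal section along the flow.

We compute the effect of one collision. Let $u_0(t)=tv+O(t^2)$ be the colliding solution, and $u_s=u_0+sw+O(s^2)$ the solution with data $\xi(s)$. The singular force $G=4c_j\nabla|u|^3$ satisfies $|\partial^nG|\ls|u|^{2-n}$. Expand $G(u_s)$ around $u_0$ to second order. For $|t|\le Cs$ the remainder is $O(s^2)$. For $|t|\ge Cs$ it is
\[
\frac{s^3}{6|t|}\,G'''(v)[w(0),w(0),w(0)]+O\big(s^3+s^4/t^2\big),
\]
because $G'''$ is even and homogeneous of degree $-1$. The error terms have integral $O(s^3)$. Hence the outgoing data again have the form \eqref{curve}. The vector $\xi_3$ follows the linearised flow, except that its momentum jumps by $\frac13G'''(v)[w(0)^3]$ at $t=0$. The fourth derivative of $|u|^3$ at $v$ in the direction $w$ is $9|w_\perp|^4/|v|$, where $w_\perp$ is the component orthogonal to $v$. So $[\xi_1,\xi_3]$ increases by
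\[
12c_j\,|w_\perp(0)|^4/|v|\ge0 .
\]
Start with a smooth curve, so that $\xi_3=0$, chosen so that $w_\perp\ne0$ at the first collision. After the length $\ell_*$ we have $[\xi_1,\xi_3]>0$. This is impossible if the return map is the identity.\qed

\end{document}
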